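\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsfonts,amsthm,amssymb,amsmath}
\usepackage{tikz,booktabs,array}
\newcolumntype{L}[1]{>{\raggedright\arraybackslash}p{#1}}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cir}[1]{\langle #1\rangle}

\title{On the Conjectures of Harborth and Kleber\\
Integral Drawings of All Planar Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

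\begin{abstract}
Harborth conjectured that every planar graph can be drawn without crossings
using straight edges of integer length, and Kleber conjectured that the
vertices can also be put on the integer lattice. Kintali recently showed that
one vertex can be inserted, at rational distances, into a quadrilateral with
rational vertices, sides and interior diagonal. This reduced both conjectures
to an open statement about pentagons. We show that an arbitrary triangulated
disk can be inserted into such a quadrilateral, under a genericity condition
that the insertion preserves. Both conjectures follow unconditionally. The
construction places large outerplanar parts of the graph on circles, so that no
step needs a point at rational distance from five unrelated points.
\end{abstract}

\section{Introduction}\label{sec:intro}

Harborth's conjecture~\cite{HKMS,KH} asks for a plane straight-line drawing with
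integer edge lengths of an arbitrary finite simple planar graph.
Kleber's conjecture~\cite{Kleber} asks in addition for vertices in $\Z^2$. We
call a drawing with both properties \emph{integral}, and we call it
\emph{rational} if its coordinates and edge lengths are in $\Q$. Clearing
denominators turns a rational drawing into an integral one.

Kemnitz and Harborth~\cite{KH} proposed to build a rational drawing of a
triangulation by inserting vertices of degree three, four and five. Degree three
is covered by a theorem of Almering~\cite{Almering}, and Kintali~\cite{Kintali}
settled degree four. Degree five is open. In this paper we replace the insertion
of one vertex by the insertion of the whole interior of a triangle or
quadrilateral. The neighbors of a vertex can then be arranged in advance so that
all but one or two of its edges have rational length automatically.

\subsection{Basics}

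For $p,q\in\Q^2$ we write $p\sim q$ if $|p-q|\in\Q$. A \emph{rational triangle}
consists of three non-collinear points of $\Q^2$ at pairwise rational distances.
An ordered triple of points is \emph{positive} if it is a non-degenerate
counterclockwise triangle. A point is \emph{outside} a circle if it is not in
the closed disk bounded by the circle.

A \emph{triangulated disk} is a finite simple plane graph whose outer face is
bounded by a cycle and whose other faces are triangles. The word \emph{face}
will always mean a bounded face. A \emph{chord} is a non-boundary edge joining
two boundary vertices.

\begin{definition}[Realization]
A \emph{realization} of a triangulated disk places its vertices in $\Q^2$ so
that every edge has rational length and the vertices of every face, listed
counterclockwise, form a positive triple.
\end{definition}

We use the same letter for a vertex and its position. The following standard
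fact lets us verify planarity one face at a time.

\begin{lemma}[Positive faces give an embedding
{\cite[Theorem~1]{Lipman}}]\label{lem:embedding}
If a realization maps the boundary cycle to a simple counterclockwise polygon,
then it is a rational drawing with the given embedding.
\end{lemma}

\begin{proof}
Extend the map affinely over the faces. For a point on no edge image, the number
of faces covering it is the winding number of the boundary: one inside the
polygon and zero outside. The map is open on the interior of the disk, because
the two faces at an edge lie on opposite sides of it and the faces at a vertex
wind around it at least once. Hence interior points map into the open polygon.
Two of them cannot have the same image, since an open set would then be covered
twice.
\end{proof}

For a line $\ell$ and two points $q,r$, let $b,d$ be their signed distances from
$\ell$, and let $h$ be the distance between their projections to $\ell$. Put
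\[
\Phi(\ell;q,r)=h^2\,(b^2-d^2)\,\bigl(16h^4b^2d^2-(b^2-d^2)^4\bigr).
\]
A line is \emph{spanned} by a set $S$ if it contains two points of $S$, and a
circle is spanned by $S$ if it contains three.

\begin{definition}[Generic set]
A finite non-collinear set $S\subset\Q^2$ is \emph{generic} if:
\begin{itemize}
\item[(G1)] $\Phi(\ell;q,r)\ne0$ for every spanned line $\ell$ and all distinct
$q,r\in S$ that are not both on $\ell$;
\item[(G2)] no spanned line is tangent or normal to a spanned circle at a point
of $S$.
\end{itemize}
\end{definition}

By (G1), distinct spanned lines are neither parallel nor perpendicular. A
generic set may contain many collinear or concyclic points. The vertices of a
rational triangle without a right angle form a generic set.

\subsection{Main results and scope}

\begin{maintheorem}[Filling theorem]\label{thm:filling}
Let $\Omega$ be a triangulated disk with counterclockwise boundary $p_1p_2p_3$
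or $p_1p_2p_3p_4$. In the second case assume that $p_2p_4$ is not an edge.
Place the boundary vertices at points of a generic set $S$ so that
$(p_1,p_2,p_3)$ and, in the second case, $(p_1,p_3,p_4)$ are positive rational
triangles. Then the placement extends to a rational drawing of $\Omega$, with
the given embedding, whose vertices together with $S$ form a generic set.
\end{maintheorem}

\begin{maintheorem}[Integral drawing theorem]\label{thm:main}
Every finite simple plane graph has an integral drawing with the same embedding
and the same outer face. Thus the conjectures of Harborth and Kleber hold.
\end{maintheorem}

The quadrilateral in Theorem~\ref{thm:filling} may be convex or concave, and it
may have a flat angle. The main theorems of~\cite{Kintali} concern the disk with
one interior vertex. For that disk they also cover non-generic quadrilaterals,
which we do not treat. The conclusion of Theorem~\ref{thm:main} is obtained
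in~\cite[Section~1.8]{Kintali} under a conjecture on insertion into pentagons.
We neither use nor prove that conjecture. We give no bound on the size of the
drawing.

\subsection{Related work}

Geelen, Guo and McKinnon~\cite{GGM} used Berry's extension~\cite{Berry} of
Almering's theorem to draw cubic planar graphs. Further sparse classes were
treated by Biedl~\cite{Biedl}, Sun~\cite{Sun} and Benediktovich~\cite{Ben}, and
Chang and Sun~\cite{CS} proved Harborth's conjecture for $4$-regular planar
graphs. B\"ungener et al.~\cite{BFKMZ} survey these results and give small grids
for trees and cacti. Corvaja, Turchet and Zannier~\cite{CTZ} showed that rational
distances from four or more fixed points lead to surfaces of general type. One
therefore does not expect a density theorem that would insert a vertex of
degree five.

Our arithmetic comes from earlier work. Placing a vertex on an auxiliary
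diagonal is the idea of Kemnitz and Harborth~\cite{KH}. Density on such a line
follows from Love's torsion criterion~\cite{Love}, and we use it in the form
given by Kintali. Lemma~\ref{lem:circle} adapts the circumcircle argument
of~\cite[Section~5]{Kintali}, including its use of Fermat's quartic. Rational
distance sets on circles, and their behavior under inversion, are classical;
see~\cite{SdZ}. A recursion on regions bounded by two paths and two edges occurs,
for a different purpose, in the path decompositions of van den Heuvel et
al.~\cite{HOQRS}. The new ingredients here are the decomposition of
Section~\ref{sec:comb} and its realization in Section~\ref{sec:geom}.

\subsection{Results at a glance}

\begin{center}\small
\begin{tabular}{@{}L{.25\linewidth}L{.46\linewidth}L{.2\linewidth}@{}}
\toprule
Configuration & Conclusion & Result\\
\midrule
A circular arc and a point & Every pocket can be realized between them.
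& Proposition~\ref{prop:pocket}\\
Two converging arcs & Every tame horn can be realized between them.
& Proposition~\ref{prop:horn}\\
Generic triangle or quadrilateral & Any triangulated interior without the
second diagonal can be inserted. & Theorem~\ref{thm:filling}\\
Plane graph & An integral drawing exists. & Theorem~\ref{thm:main}\\
\bottomrule
\end{tabular}
\end{center}

\subsection{Proof strategy and organization}

The circumcircle of a rational triangle carries a dense set of points at
pairwise rational distances. A triangulated polygon without interior vertices
can be inscribed in this set, and each new vertex of the polygon can also be
given one neighbor outside the circle. A new vertex on a line can be given two
neighbors off the line. Section~\ref{sec:arith} proves these placement rules.

The graph between two inscribed polygons with a common vertex is a \emph{horn}.
Edges joining its two sides cut it into cells. In Section~\ref{sec:comb} we
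enlarge one of the two polygons until each cell can be crossed by at most two
new polygons that meet at a vertex $u$. What remains of the cell consists of
smaller horns and of simpler regions called \emph{pockets}. The enlargement is
possible when one side of the cell runs through the neighborhoods of at most two
vertices, and the new polygons are chosen to reproduce this property.

Section~\ref{sec:geom} positions $u$ and the new circles so that the smaller
horns can be drawn by induction. Section~\ref{sec:completion} starts the
recursion and removes the assumption, made in Sections~\ref{sec:comb}
and~\ref{sec:geom}, that there are no short separating cycles.

\section{Arithmetic tools}\label{sec:arith}

\subsection{Three known results}

\begin{theorem}[Almering~\cite{Almering}]\label{thm:almering}
For a rational triangle $pqr$, the points $v\in\Q^2$ with $v\sim p,q,r$ are
dense in $\R^2$.
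\end{theorem}

Almering's theorem concerns the distances. Rational coordinates follow by
subtracting the equations for the squared distances. Next let
$\mathcal S=\{\alpha\in\Q:\sqrt{1+\alpha^2}\in\Q\}$.

\begin{theorem}[Love {\cite[Theorem~1.4]{Love}}; density form in
{\cite[Section~3.2]{Kintali}}]\label{thm:love}
Let $r,s\in\Q^\times$ satisfy $s\ne\pm1$ and $4r^2s\ne\pm(1-s^2)^2$. Then
$\{\alpha\in\mathcal S:r-s\alpha\in\mathcal S\}$ is dense in $\R$.
\end{theorem}

\begin{lemma}[Fermat; see {\cite[Section~2.3]{Kintali}}]\label{lem:fermat}
If $k\in\Q^\times$, then $k^4+6k^2+1$ is not a rational square.
\end{lemma}

\subsection{Lines and circles}

We identify $\Q^2$ with $\Q(i)$ when convenient.

\begin{lemma}[Density on a line]\label{lem:line}
Let $\ell$ be the line through distinct points $p\sim q$, and let
$e,e'\in\Q^2\setminus\ell$ satisfy $\Phi(\ell;e,e')\ne0$. Then the rational
points $v\in\ell$ with $v\sim p,q,e,e'$ are dense in $\ell$.
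\end{lemma}

\begin{proof}
Since $(q-p)/|q-p|\in\Q(i)$, an isometry defined over $\Q$ takes $\ell$ to the
horizontal axis, with $e=(0,b)$ and $e'=(h,d)$. Put $r=h/d$ and $s=b/d$. The
condition $\Phi\ne0$ gives the hypotheses of Theorem~\ref{thm:love}. The point
$(b\alpha,0)$ has distances $|b|\sqrt{1+\alpha^2}$ and
$|d|\sqrt{1+(r-s\alpha)^2}$ from $e$ and $e'$. Its distances from $p$ and $q$
are rational whenever $\alpha$ is.
\end{proof}

For a rational triangle $pqr$, let $\cir{p,q,r}$ be its circumcircle. Call a
rational point $v$ of this circle \emph{marked} if $v\sim p$.

\begin{lemma}[Marked points]\label{lem:marked}
Any two marked points of $\cir{p,q,r}$ are at rational distance. In particular,
the marking does not depend on the order of $p,q,r$.
\end{lemma}

\begin{proof}
The cross-ratio of four distinct concyclic points of $\Q(i)$ is real, hence
rational. If $v\notin\{p,q,r\}$ is marked, it follows that
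$|v-q||r-p|/(|v-p||r-q|)\in\Q$. So $v\sim q$, and likewise $v\sim r$. If $v'$ is
a second such point, then $|v-v'||p-q|/(|v-p||v'-q|)\in\Q$, so $v\sim v'$.
\end{proof}

Consequently, \emph{a triangulated disk without interior vertices is realized by
any placement of its vertices at marked points of one circle in the correct
cyclic order}. We say that the disk is then \emph{inscribed}.

\begin{lemma}[Density on a circle]\label{lem:circle}
Let $p$ be a marked point of $\Gamma$, and let $e\sim p$ be outside $\Gamma$.
Suppose that the line $pe$ is neither tangent nor normal to $\Gamma$ at $p$.
Then the marked points $v$ with $v\sim e$ are dense in $\Gamma$.
\end{lemma}

\begin{proof}
If $q,r$ are two further marked points, the tangent at $p$ has direction
$(q-p)(r-p)/(q-r)$, an element of $\Q(i)$ of rational modulus. After an isometry
defined over $\Q$ we may therefore assume that $p=0$ and that $\Gamma$ is
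$x^2+y^2=2Ry$, with $R\in\Q_{>0}$. The inversion $v^*=v/|v|^2$ preserves
rational points and maps $\Gamma\setminus\{0\}$ onto the line $\ell$ given by
$y=1/(2R)$. We have $|v^*|=1/|v|$ and $|v^*-e^*|=|v-e|/(|v||e|)$. By
Lemma~\ref{lem:line}, it suffices to prove that $\Phi(\ell;0,e^*)\ne0$.

Write $e=(e_1,e_2)$. The quantities in $\Phi$ are
\[
b=\frac1{2R}>0,\qquad d=\frac{|e|^2-2Re_2}{2R|e|^2}>0,\qquad
h=\frac{|e_1|}{|e|^2}.
\]
Here $h\ne0$ because $pe$ is not normal, and $b\ne d$ because it is not tangent.
So $\Phi=0$ would give $4h^2bd=(b^2-d^2)^2$. Then $d/b=k^2$ for some
$k\in\Q^\times$, and
\[
\frac1{|e|^2}=h^2+(b-d)^2=(b-d)^2\,\frac{k^4+6k^2+1}{4k^2}.
\]
As $|e|\in\Q$, this contradicts Lemma~\ref{lem:fermat}.
\end{proof}

\subsection{Preserving genericity}

\begin{lemma}[Generic extension]\label{lem:generic}
Let $S$ be generic. The points $v\in\Q^2\setminus S$ for which $S\cup\{v\}$ is
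not generic lie on finitely many real algebraic curves. Only finitely many of
these points lie on any line or circle $C$ spanned by $S$.
\end{lemma}

\begin{proof}
There are finitely many new conditions. We describe the curve on which each can
fail and show that it fails at finitely many points of $C$. Throughout,
``spanned'' refers to $S$.

\emph{(G1) for a spanned line $\ell$ and points $q\in S$ and $v$.}
Take coordinates with $\ell$ as horizontal axis, $q=(0,b)$ and $v=(h,d)$. The
condition can fail only on the lines $h=0$ and $d=\pm b$ and, if $b\ne0$, on the
quartics $4h^2bd=\pm(b^2-d^2)^2$. These quartics have leading form $d^4$ up to
sign, so they contain no circle and no non-horizontal line. Substitution shows
that they contain no horizontal line. The listed lines are perpendicular or
parallel to $\ell$, so none is spanned unless it is $\ell$ itself. In that case
$q,v\in\ell$, and there is no condition.

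\emph{(G1) for the line $pv$, where $p\in S$.}
If $C$ is a line through $p$, then $pv=C$ is spanned and nothing new is
required on $C$. Otherwise each line through $p$ meets $C$ at most twice. For
distinct $q,r\in S$, the equation $\Phi(pv;q,r)=0$ is a homogeneous polynomial
equation in $v-p$. It is not an identity, because some spanned line through $p$
does not contain both $q$ and $r$. It thus excludes finitely many lines through
$p$. For the pair $q,v$, the condition excludes the circle with diameter
$[p,q]$. This circle is not spanned, as $S$ determines no right angle.

\emph{(G2) at a point $p\in S$.}
For a spanned circle and the line $pv$, we exclude the tangent and the normal at
$p$. For the circle through $p,q,v$ and the line $pe$, where $q,e\in S$, we
exclude at most two circles through $p$ and $q$. By (G2) for $S$, none of these
curves is spanned. If the line contains two of the three points defining the
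circle, then (G2) only forbids a right angle, so it follows from (G1). This last
remark applies at the point $v$ as well.

\emph{(G2) at $v$.}
It remains to consider the circle through $v,p,q$ and the line $ve$, for
distinct $p,q,e\in S$. The condition fails exactly when the nonconstant rational
function
\[
\kappa(v)=\left(\frac{(p-v)(q-v)}{(p-q)(e-v)}\right)^2
\]
is real. Suppose that this happens at infinitely many points of $C$. By the
reflection principle, the reflection in $C$ preserves the set of zeros $\{p,q\}$
and the set of poles $\{e,\infty\}$. If $C$ is a circle, then $e$ is its center,
contrary to (G2). If $C$ is a line, then either $pq$ is perpendicular to $C$,
contrary to (G1), or $p,q\in C$. In the latter case $v,p,q$ are collinear and
there is no condition.
\end{proof}

Theorem~\ref{thm:almering} and Lemmas~\ref{lem:line}--\ref{lem:generic} combine
into the only arithmetic statement needed later.

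\begin{proposition}[Placement rules]\label{prop:rules}
Let $S$ be generic. In each case below, the rational points $v$ that have the
stated property and make $S\cup\{v\}$ generic are dense in the stated set.
\begin{itemize}
\item[\textup{(P1)}] In the plane: $v\sim p,q,r$, where $pqr$ is a rational
triangle in $S$.
\item[\textup{(P2)}] In the line through distinct points $p\sim q$ of $S$:
$v\sim p,q,e,e'$, where $e,e'\in S$ are distinct and off the line.
\item[\textup{(P3)}] In the circumcircle of a rational triangle in $S$: $v$ is
marked and $v\sim e$, where $e\in S$ is outside the circle and $e\sim p$ for
some marked point $p\in S$.
\end{itemize}
\end{proposition}

\section{Horns and pockets}\label{sec:comb}

A triangulated disk is \emph{tight} if no cycle of length three or four, other
than the outer cycle, encloses a vertex. In this section and the next we fix a
tight disk $\Omega$. A \emph{region} is the triangulated disk bounded by a cycle
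of $\Omega$ other than the outer one. Every triangle in a region is a face.

\subsection{Taut paths}

A path in a region is \emph{induced} if no edge of the region joins two
non-consecutive vertices of the path. We use three elementary facts.
\begin{itemize}
\item[(F1)] In a chordless region that is not a face, the face on any boundary
edge has an interior third vertex.
\item[(F2)] The neighbors of a boundary vertex in a region, in rotational order,
form an induced path. Indeed, two adjacent neighbors span a face with it.
\item[(F3)] List the edges leaving an induced boundary path in their order along
that path. Consecutive edges lie on a common face, so their far ends are equal
or adjacent. These ends form the \emph{neighbor walk} of the path.
\end{itemize}

\begin{definition}[Taut and nearly taut]
A boundary path of a region is \emph{taut} if any two of its vertices with a
common interior neighbor are consecutive on it. A boundary path
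$y_0\cdots y_l$ is \emph{nearly taut} if $y_0\cdots y_m$ and $y_m\cdots y_l$ are
taut for some $m$.
\end{definition}

Both properties pass to subpaths, also when these are viewed as boundary paths
of a smaller region.

\begin{lemma}[Fans are taut]\label{lem:fan}
If the vertices of an induced boundary path of a region $R$ have a common
neighbor $o\notin R$ in $\Omega$, then the path is taut.
\end{lemma}

\begin{proof}
Let an interior vertex $g$ of $R$ be adjacent to vertices $y,y'$ of the path.
The cycle $oygy'$ is not the outer cycle, so it encloses no vertex and has a
chord inside it. Since $g$ is interior to $R$, this chord is not $og$. Thus
$gyy'$ is a face. It lies in $R$, so $y$ and $y'$ are consecutive.
\end{proof}

\subsection{Cells and halves}

\begin{definition}[Pocket and horn]
A \emph{pocket} is a region whose boundary consists of an induced path, its
\emph{base}, and one further vertex, its \emph{apex}.

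A \emph{horn} is a region whose boundary consists of an edge $x_0y_0$, its
\emph{mouth}, and two induced paths $X$ and $Y$ from $x_0$ and $y_0$ to a common
vertex $t$, its \emph{tip}. A \emph{rung} is an edge of the horn between $X-t$
and $Y-t$. The rungs cut the horn into a sequence of chordless regions, its
\emph{cells}, the last of which contains $t$. Each cell has an $X$-side and a
$Y$-side. The horn is \emph{tame} (along $Y$) if the $Y$-side of every cell is
nearly taut in that cell.
\end{definition}

A cell is \emph{trivial} if it is a face or if one of its sides is a single
vertex. A trivial last cell is a face, and every other trivial cell is a pocket.

Order $X$ and $Y$ toward the tip, and use interval notation for their subpaths.
Let $L$ be a non-trivial cell with sides $X[x,x']$ and $Y[c,c']$. In the last
cell, $x'=c'=t$. A \emph{link} of $L$ is an interior vertex with neighbors on
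both $X-t$ and $Y-t$. By (F1), the face on the rung $xc$ provides a link.

Given a link $u$, let $a,a'$ be its first and last neighbors on $X$, and let
$z,z'$ be its first and last neighbors on $Y$. The edges to these vertices cut
$L$ into the following parts; see Figure~\ref{fig:cell}.
\begin{itemize}
\item Pockets with apex $u$ and bases $X[a,a']$ and $Y[z,z']$, present when
$a\ne a'$ and $z\ne z'$ respectively.
\item The \emph{rear half}, which contains the rung $xc$.
\item The \emph{front half}, which is absent if $u$ is adjacent to $t$.
\end{itemize}
Each half is chordless. We give it two \emph{corners} $\alpha,\gamma$ and two
\emph{flanks} $P,Z$:
\begin{center}
\begin{tabular}{@{}lcccc@{}}
\toprule
Half & $\alpha$ & $\gamma$ & $P$ & $Z$\\
\midrule
Rear & $a$ & $c$ & $X[x,a)$ & $Y(c,z]$\\
Front, not in the last cell & $a'$ & $c'$ & $X(a',x']$ & $Y[z',c')$\\
Front, in the last cell & $u$ & $t$ & $X[a',t)$ & $Y[z',t)$\\
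\bottomrule
\end{tabular}
\end{center}
In every case the boundary reads $u,\alpha,P,\gamma,Z$ in cyclic order. Flanks
may be empty in the first two rows. A half is \emph{wide} if none of its
interior vertices has neighbors on both flanks.

\begin{figure}[htbp]
\centering
\begin{tikzpicture}[x=1.25cm,y=1.05cm,line join=round,
 every node/.style={font=\small}]
\filldraw[fill=gray!20] (2.6,0)--(3.5,1.5) to[bend right=12] (0,3)
 to[bend right=12] (2.6,0);
\filldraw[fill=gray!20] (4.4,0)--(3.5,1.5) to[bend left=12] (7,3)
 to[bend left=12] (4.4,0);
\draw[thick] (0,0)--(7,0) (0,3)--(7,3);
\draw (0,0)--(0,3) (7,0)--(7,3) (2.7,3)--(3.5,1.5)--(4.3,3);
\fill (0,0) circle (1.4pt) node[below] {$x$};
\fill (2.6,0) circle (1.4pt) node[below] {$a$};
\fill (4.4,0) circle (1.4pt) node[below] {$a'$};
\fill (7,0) circle (1.4pt) node[below] {$x'$};
\fill (0,3) circle (1.4pt) node[above] {$c$};
\fill (2.7,3) circle (1.4pt) node[above] {$z$};
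\fill (4.3,3) circle (1.4pt) node[above] {$z'$};
\fill (7,3) circle (1.4pt) node[above] {$c'$};
\fill (3.5,1.5) circle (1.4pt) node[below=4pt] {$u$};
\node at (2.1,1.4) {$Q$}; \node at (4.9,1.4) {$Q'$};
\node at (3.5,.3) {pocket}; \node at (3.5,2.7) {pocket};
\node at (.6,.5) {horn}; \node at (6.4,.5) {horn};
\node at (2.3,2.65) {horn}; \node at (4.7,2.65) {horn};
\end{tikzpicture}
\caption{A prepared cell other than the last, drawn schematically. The tip lies
to the right. The shaded ribbons have no interior vertices and will be inscribed
in two new circles.}\label{fig:cell}
\end{figure}

\begin{definition}[Prepared cell]
A non-trivial cell is \emph{prepared} if it has a link for which every half is
wide and has its flank $Z$ empty or nearly taut.
\end{definition}

\subsection{Preparing the cells}

An \emph{ear} of a horn is a face $ygy'$ with $yy'$ an edge of $Y$ and $g$
interior. To remove the ear, delete the edge $yy'$ and insert $g$ into $Y$
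between $y$ and $y'$.

\begin{lemma}[Ear removal]\label{lem:ears}
A sequence of ear removals turns any tame horn into a horn whose cells are all
trivial or prepared.
\end{lemma}

\begin{proof}
Let $L$ be a non-trivial cell with $Y$-side $y_0\cdots y_l$, where
$y_0\cdots y_m$ and $y_m\cdots y_l$ are taut. We turn $L$ into one trivial or
prepared cell, together with cells that have nearly taut $Y$-sides and fewer
interior vertices than $L$. Repeating this proves the lemma.

\emph{Choosing the link.}
For any link $u$, every other link lies in the rear or the front half of $u$.
This orders the links linearly. By planarity, if $u$ precedes $v$, then no
$Y$-neighbor of $u$ comes after a $Y$-neighbor of $v$. Let $u$ be the last link
having a neighbor $y_j$ with $j<m$, or the first link if there is none. Links
after $u$ then have all their $Y$-neighbors in $y_m\cdots y_l$. Links before $u$
have them all in $y_0\cdots y_m$.

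\emph{Removing ears in front of $u$.}
If no link after $u$ has a $Y$-neighbor other than $y_l$, do nothing. Otherwise
the link $v$ immediately after $u$ has such a neighbor. Let $y_j$ be its first
one, so that $m\le j<l$. List the neighbors of $y_j$ in $L$, from $y_{j+1}$ to
$v$, as
\[
y_{j+1}=g_0,\ g_1,\ \dots,\ g_r=v.
\]
Since $L$ is chordless, $g_1,\dots,g_r$ are interior. Remove the ears
$y_jg_ig_{i-1}$ for $i=1,\dots,r$. This replaces the edge $y_jy_{j+1}$ by the
path $y_jg_r\cdots g_1y_{j+1}$.

The new path $Y$ is induced in the remaining region. Indeed, $g_0\cdots g_r$ is
induced by (F2), and the edges $y_jg_i$ with $i<r$ have been deleted. The
vertices $g_1,\dots,g_{r-1}$ lie in front of a path from $y_j$ through $v$ to
$X$, so none of $g_1,\dots,g_r$ has a $Y$-neighbor before $y_j$. Tautness of
$y_m\cdots y_l$ shows that none has a $Y$-neighbor after $y_{j+1}$.

The vertex $v$ is now an end of a rung. Each new cell beyond the first rung at
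$v$ has its $Y$-side in the concatenation of $g_r\cdots g_0$ and
$y_{j+1}\cdots y_l$. Such a cell does not contain $y_j$, so its $Y$-side is
nearly taut by Lemma~\ref{lem:fan}.

\emph{Removing ears behind $u$.}
If some link before $u$ has a $Y$-neighbor other than $y_0$, apply the mirror
construction to the link immediately before $u$, using its last $Y$-neighbor
and the tautness of $y_0\cdots y_m$. The two constructions take place in
different halves of $u$, so they do not interfere.

\emph{The cell containing $u$.}
All the other new cells have nearly taut $Y$-sides and fewer interior vertices
than $L$. Suppose that the cell containing $u$ is non-trivial. It still contains
the original neighbors of $u$ on $X$ and $Y$. The flank $Z$ of its front half is
therefore empty or a subpath of the original path $y_0\cdots y_{l-1}$, hence
nearly taut. An interior vertex of this half with neighbors on both flanks would
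be a link of $L$ after $u$ with a $Y$-neighbor other than $y_l$. Then $v$ was
defined, and this link would lie strictly between $u$ and $v$, which is
impossible. So the front half is wide. The same argument applies to the rear
half, and the cell is prepared.
\end{proof}

\subsection{Crossing a wide half}

\begin{lemma}[Ribbon lemma]\label{lem:ribbon}
Let $H$ be a wide half whose flank $Z$ is empty or nearly taut. Then $H$
contains a region $Q$ without interior vertices, bounded by a path $A$ from
$\alpha$ to $\gamma$, a path $B$ from $u$ to $\gamma$, and the edge $u\alpha$ if
$\alpha\ne u$, with the following properties.
\begin{itemize}
\item[\textup{(i)}] If $P$ is empty, then $A$ is the edge $\alpha\gamma$.
Otherwise the part of $H$ between $P$ and $A$ is a horn that is tame along $A$.
If $\alpha\ne u$, its tip is $\alpha$ and its mouth joins $\gamma$ to $P$. If
$\alpha=u$, its tip is $\gamma$ and its mouth joins $u$ to $P$.
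\item[\textup{(ii)}] If $Z$ is empty, then $B$ is the edge $u\gamma$. Otherwise
the part of $H$ between $B$ and $Z$ is a horn that is tame along $Z+\gamma$. Its
tip is $\gamma$ and its mouth joins $u$ to $Z$.
\end{itemize}
\end{lemma}

We call $Q$ the \emph{ribbon} of the half.

\begin{proof}
\emph{A path next to $P$.}
If $P$ is empty, let $N$ be the edge $\alpha\gamma$. Otherwise the neighbor walk
of $P$ runs from $\alpha$ to $\gamma$. Its other vertices are interior, because
$H$ is chordless. Let $N$ be a shortest path in $H$ from $\alpha$ to $\gamma$
using only vertices of this walk. Then $N$ is induced, and each of its internal
vertices has a neighbor on $P$. Since $H$ is wide, no internal vertex of $N$ has
a neighbor on $Z$.

\emph{A path next to $N$.}
We define a path $M$ from a vertex $b_0$ to a vertex $b_1$. If $Z$ is empty, let
$M$ be the single vertex $b_0=b_1=u$. Otherwise let $b_1$ be the third vertex of
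the face of $H$ on the boundary edge from $\gamma$ to $Z$. Put $b_0=u$ if
$\alpha\ne u$. If $\alpha=u$, let $b_0$ be the third vertex of the face of $H$
on the boundary edge from $u$ to $Z$.

Consider the neighbor walk of $N$ in the part of $H$ between $N$ and $Z$. The
only edges from $N$ to $Z$ are boundary edges of $H$. So the walk contains a
walk from $b_0$ to $b_1$ that avoids $Z$. Let $M$ be a shortest path in $H$ from
$b_0$ to $b_1$ using only its vertices.

In all cases $M$ is induced, and every vertex of $M$ has an edge to $N$ within
the region $H'$ bounded by $N$, $M$, $\alpha b_0$ and $\gamma b_1$. Let $Q$ be
the union of the faces of $H'$ that have a vertex on $M$. Let $B$ be the path
$M$ extended by the edge $b_1\gamma$ and, if $\alpha=u$, by the edge $ub_0$.

\emph{The path $A$.}
Cut $H'$ along all edges between $N$ and $M$. Each piece is chordless, and its
side on $M$ is one vertex or one edge. Consider a piece that is not a face, and
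let $n,n'$ be the ends of its side on $N$. They are distinct, since otherwise
the piece would be a triangle.

If its side on $M$ is a vertex $y$, then the neighbors of $y$ in the piece form
an induced path from $n$ to $n'$, by (F2). If its side is an edge $yy'$, let $f$
be the interior third vertex of the face on $yy'$. Concatenate the neighbors of
$y$ from $n$ to $f$ with the neighbors of $y'$ from $f$ to $n'$. These two paths
share only $f$, because every triangle is a face. An edge between them that
avoids $f$ would form, with $y$ and $y'$, a $4$-cycle enclosing $f$. So the
concatenation is again an induced path.

In either case the internal vertices of this path are interior to the piece.
Replace the side on $N$ of each such piece by this path, and call the result
$A$. Then $Q$ is bounded as stated, and all its vertices lie on $A$ or $B$.

\emph{Proof of \textup{(i)}.}
If $P$ is empty, every piece is a chordless region with at most four boundary
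vertices, hence a face. So $A=N$. Suppose that $P$ is nonempty. The path $A$ is
induced in the region between $P$ and $A$, because $N$ and the replacement paths
are induced and each new vertex has neighbors only in its own piece. As $H$ is
chordless, this region is a horn with the stated tip and mouth.

Every vertex of $A\cap N$ other than the tip has a neighbor on $P$, so it is an
end of a rung. The side on $A$ of any cell is therefore contained in one edge of
$N$ or in one replacement path. It is nearly taut by Lemma~\ref{lem:fan}, since
the vertices of $M$ are not in the horn.

\emph{Proof of \textup{(ii)}.}
The case of empty $Z$ is immediate. Otherwise, in the region between $B$ and
$Z$, the vertex $\gamma$ lies on just one face, and so does $u$ when $\alpha=u$.
Since $M$ is induced, $B$ is induced there, and the region is a horn. Its last
cell is the face at $\gamma$. Every other cell has its side on $Z+\gamma$
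contained in $Z$, which is nearly taut.
\end{proof}

\section{Drawing between two circles}\label{sec:geom}

\subsection{Wedges}

The \emph{angle} of a circular arc is the angle, at either end, between its
chord and its tangent ray. It equals the angle that the chord subtends at a
point of the complementary arc. An arc \emph{faces} a point if both lie on the
same side of the chord's line. We use the following fact.
\begin{itemize}
\item[(F4)] If $p,q\in\Gamma$ and $e$ is outside $\Gamma$, then the closed disk
bounded by the circle through $p,q,e$ meets $\Gamma$ exactly in the arc $pq$
that faces $e$.
\end{itemize}

Let circles $\Gamma$ and $\Delta$ cross transversally at $t$. Let $x\in\Gamma$
be outside $\Delta$ and let $y\in\Delta$ be outside $\Gamma$, with $x,t,y$
non-collinear. Consider the arc of $\Gamma$ from $x$ to $t$ that faces $y$, and
the arc of $\Delta$ from $y$ to $t$ that faces $x$. If $(x,t,y)$ is positive,
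the first runs clockwise and the second counterclockwise. They start along the
boundary of the union of the two disks in opposite directions, so they first
reach the same point $s$ of $\Gamma\cap\Delta$. Possibly $s=t$.

\begin{definition}[Wedge]
These arcs form a \emph{wedge}, with mouth $xy$ and tip $t$, if $s$ lies
strictly on the same side of the line $xy$ as $t$. We call $s$ its
\emph{meeting point}.
\end{definition}

\begin{lemma}[Advancing in a wedge]\label{lem:wedge}
In a wedge with $(x,t,y)$ positive, let $x'$ and $y'$ lie on the half-open
subarcs $[x,s)$ and $[y,s)$.
\begin{itemize}
\item[\textup{(i)}] The triples $(x',s,y')$ and $(x',t,y')$ are positive, and
$s$ lies in the closed triangle $x'ty'$. Thus $x'y'$ is the mouth of a wedge
with the same tip and meeting point.
\item[\textup{(ii)}] The point $x'$ is strictly on the outer side of the tangent
to $\Delta$ at $s$, and the angle of the arc $y's$ is less than $\angle x'sy'$.
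\item[\textup{(iii)}] The interior of the triangle $x'sy'$ contains points
outside both circles arbitrarily close to $s$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\bar s$ be the other common point of the circles. Let $\xi$ and $\eta$ be
the tangent rays at $s$ of the arcs $sx$ and $sy$. The rays
$s\bar s,\ sy,\ \eta,\ \xi,\ sx$ occur in counterclockwise order. The wedge
condition says that the angle from $sy$ to $sx$ is less than $\pi$. The ray
$sy'$ lies between $sy$ and $\eta$, and $sx'$ lies between $\xi$ and $sx$. This
gives (ii) and the positivity of $(x',s,y')$. Points strictly between $\eta$ and
$\xi$ give (iii). Finally, $\bar s$ is on the inner side of both tangent lines,
so it lies in the angle opposite to the one between $\eta$ and $\xi$. If
$t=\bar s$, it follows that $s$ is interior to the triangle $x'ty'$, which
completes (i).
\end{proof}

Let $u$ be outside a circle $\Delta$, let $p,q\in\Delta$ be non-collinear with
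$u$, and put $\omega=\angle puq$. For $0<\theta<\omega$, take the ray from $u$
inside this angle that makes the angle $\theta$ with $up$. It meets the chord
$pq$, so it first meets $\Delta$ at a point $\zeta(\theta)$ inside the triangle
$puq$. This point moves continuously and strictly monotonically along the arc
$pq$ facing $u$, in the direction from $p$ to $q$. Put $\zeta(\omega)=q$.

\begin{lemma}[Producing a wedge]\label{lem:ray}
In this situation, let a circle $F$ through $u$ and $p$ cross $\Delta$
transversally at $p$. Suppose that its arc $up$ facing $q$ has angle
$\lambda<\omega$. For $\lambda<\theta\le\omega$, this arc and the subarc of
$\Delta$ from $\zeta(\theta)$ to $p$ form a wedge with tip $p$.
\end{lemma}

\begin{proof}
The ray from $u$ to $\zeta(\theta)$ is on the outer side of the tangent to $F$
at $u$, so $\zeta(\theta)$ is outside $F$. The arc $up$ lies in the angle of
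size $\lambda$ between its chord and its tangent ray. Apart from $u$, it is
therefore strictly on the same side of the line $u\zeta(\theta)$ as $p$. In
particular, this holds for its first point on $\Delta$.
\end{proof}

\subsection{The two realization statements}

All points that have been placed belong to a generic set $S$, and all circles
that carry vertices are circumcircles of rational triangles in $S$. Every new
point will be chosen by Proposition~\ref{prop:rules} and added to $S$. So $S$
stays generic, and we do not repeat this at each step.

\begin{proposition}[Pockets]\label{prop:pocket}
Let a pocket have apex $e$ and a base from $p$ to $q$. Suppose that $p,q$ are
placed at marked points of $\Gamma$ and that $e\sim p,q$ is placed outside
$\Gamma$, forming a triangle oriented as on the boundary of the pocket. Then the
placement extends to a realization in which the vertices of the base are marked
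points, in order, of the arc $pq$ facing $e$.
\end{proposition}

\begin{proposition}[Horns]\label{prop:horn}
Let the mouth $x_0y_0$ and the tip $t$ of a tame horn be placed as the mouth and
tip of a wedge on $\Gamma$ and $\Delta$, forming a triangle oriented as on the
boundary of the horn. Suppose that $x_0,t$ are marked on $\Gamma$, that $y_0,t$
are marked on $\Delta$, and that $x_0\sim y_0$. Then the placement extends to a
realization in which the vertices of $X$ and $Y$ are marked points, in order, of
the two arcs.
\end{proposition}

We prove the two propositions together, by induction on the number of faces.
Both are invariant under reflecting the graph and the placement simultaneously.

\begin{proof}[Inductive step for Proposition~\ref{prop:pocket}]
If the base is one edge, the pocket is a face. If $e$ is adjacent to an internal
vertex $v$ of the base, use (P3) to place $v\sim e$ on the part of the arc inside
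the triangle $pqe$. The edge $ev$ splits the pocket into two smaller ones, to
which induction applies.

Otherwise the pocket is chordless, and the face on $pe$ has an interior third
vertex $w$. Deleting $e$ leaves a horn with mouth $pw$ and tip $q$, in which $X$
is the base and $Y$ consists of the neighbors of $e$ from $w$ to $q$. It is tame
by (F2) and Lemma~\ref{lem:fan}.

By (P1), place $w\sim p,q,e$ inside the triangle $pqe$ and outside $\Gamma$, so
that $F=\cir{w,q,e}$ is not tangent to $\Gamma$ at $q$. The last requirement
excludes at most one circle. The arc $wq$ of $F$ facing $p$ avoids $e$, and its
angle is $\angle weq<\angle peq<\angle pwq$. By Lemma~\ref{lem:ray}, with
$\theta=\omega$, we have a wedge with mouth $pw$ and tip $q$. Realize the horn by
induction. The face $pwe$ has the correct orientation, and the other faces at
$e$ form a disk inscribed in $F$.
\end{proof}

\subsection{The inductive step for horns}

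We may assume that $(x_0,t,y_0)$ is positive. Then the arc of $\Gamma$ runs
clockwise and that of $\Delta$ runs counterclockwise. Let $s$ be their meeting
point.

Apply Lemma~\ref{lem:ears}. It suffices to realize the resulting horn: the
vertices of each removed ear will then be marked points of $\Delta$ in the
correct order, so the ear will be inscribed. Hence we may assume that every cell
is trivial or prepared, in place of tameness.

We treat the cells in order. On reaching a cell, its first rung $xc$ will have
been placed at marked points $x\in[x_0,s)$ and $c\in[y_0,s)$ with $x\sim c$.
Lemma~\ref{lem:wedge} applies to this rung.

\subsubsection{Trivial cells}

A trivial last cell is the face $(x,t,c)$, which is a positive rational
triangle. Consider another trivial cell, with sides $X[x,x']$ and $\{c\}$. By
(P3), place $x'\sim c$ on the arc $(x,s)$, so close to $s$ that $(x,x',c)$ is
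positive. Then apply Proposition~\ref{prop:pocket}. A cell whose $X$-side is a
single vertex is treated symmetrically.

\subsubsection{Prepared cells: the required configuration}

Use the notation $u,a,a',z,z',x',c'$ of Section~\ref{sec:comb}.
Lemma~\ref{lem:ribbon} gives a rear ribbon $Q$ and, if there is a front half, a
front ribbon $Q'$. The rest of the cell consists of at most four tame horns and
at most two pockets, all with fewer faces than the original horn.

We will place $x,a,a',x'$ in weakly increasing order at marked points of the arc
of $\Gamma$, and $c,z,z',c'$ likewise on $\Delta$. Two of these points coincide
only when they are the same vertex. We will place $u$ outside both circles, with
$u\sim a,a',z,z'$, and choose circles $F$ and $F'$ for $Q$ and $Q'$. The vertex
$u$ and the corners of each half will be marked on the circle of its ribbon.

We must check that each pocket receives a correctly oriented triangle, that each
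horn receives a correctly oriented wedge with a mouth of rational length, and
that the arcs assigned to the paths $A,B$ of each ribbon lie in the correct
cyclic order. Induction then realizes the horns and pockets. These share only
vertices that have already been placed, so their realizations agree. The ribbons
are inscribed in $F$ and $F'$, and the whole cell is realized.

\emph{The first corner.}
If $a\ne x$, use (P3) to place $a\sim c$ on the arc $(x,s)$ so that $(x,a,c)$ is
positive. In all cases we will take
\[
F=\cir{a,u,c},
\]
with $u$ close to $s$. The circle through $a,s,c$ crosses $\Gamma$ transversally
at $a$ and $s$, and it crosses $\Delta$ transversally at $c$ and $s$. By (F4),
the arc $[x,a)$ is outside it. Hence there is a neighborhood $U$ of $s$ such
that, for all $u\in U$,
\begin{equation}\label{eq:U}
\begin{gathered}
(a,u,c)\text{ is positive},\qquad\text{the arc }[x,a)\text{ is outside }F,\\
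F\text{ crosses }\Gamma\text{ at }a\text{ and }\Delta\text{ at }c
\text{ transversally}.
\end{gathered}
\end{equation}
If $a\ne x$, this gives a wedge on $\Gamma$ and $F$ with mouth $xc$, whose tip
and meeting point are both $a$. Its arc on $F$ is the arc $ca$ avoiding $u$.
This is the wedge for the rear horn next to $X$.

\subsubsection{A prepared cell other than the last}\label{sec:middle}

Here $c\ne c'$. We make the choices below in order, each after the earlier ones
have been fixed.

\emph{Step 1: an auxiliary line.}
By (P3), choose a marked point $d\sim c$ on the arc $(a,s)$, close to $s$. If
$a'\ne a$, place $a'$ at $d$; otherwise $d$ is only an auxiliary point. In
either case $a'\sim c$.

Let $m$ be the second intersection of the line $cd$ with $\Delta$. As $d\to s$
we have $m\to s$. Since $(d,s,c)$ is positive, $d$ is on the same side of the
line $cs$ as the arc $(c,s)$. So $m$ lies on that arc when $d$ is close to $s$.
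It lies between $c$ and $d$, because $d$ is outside $\Delta$.

Let $\beta$ be the angle of the arc $cm$. By Lemma~\ref{lem:wedge}(ii), the
limit of $\angle cam+\beta$ is less than $\angle cas+\angle asc<\pi$. Take $d$ so
close to $s$ that
\begin{equation}\label{eq:beta}
m\in U,\qquad (a,d,c)\text{ is positive},\qquad \angle cam<\pi-\beta,
\end{equation}
and that $a'$ is strictly on the outer side of the tangent to $\Delta$ at $m$.
The last condition is automatic if $a'=d$. If $a'=a$, it follows from
Lemma~\ref{lem:wedge}(ii) by continuity.

\emph{Step 2: the corner $c'$.}
By (P3), place $c'\sim a'$ on the arc $(m,s)$, close to $m$. As $c'\to m$, we
have $\angle ma'c'\to0$ and $\angle cmc'\to\pi-\beta$. By Step~1 we can arrange
that $(a',c',m)$ is positive and that
\begin{equation}\label{eq:room}
\angle cam+\angle ma'c'<\angle cmc'.
\end{equation}
Excluding at most one position of $c'$, we also arrange that the circle through
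$a',c',m$ is not tangent to $\Gamma$ at $a'$. By (F4), its closed disk meets
$\Delta$ only in the arc $[m,c']$. In particular, $s$ is outside it.

\emph{Step 3: the link.}
The points $a$ and $c'$ are off the line $cd$. By (P2), place $u\sim c,d,a,c'$
on the open segment from $m$ to $d$, close to $m$. Then $u\sim a'$, and we put
\[
F'=\cir{a',c',u}.
\]
The point $u$ is outside $\Delta$. It is outside $\Gamma$ and in $U$ if it is
close enough to $m$. The other open conditions established at $m$ also persist.
Thus $(a',c',u)$ and $(c,u,c')$ are positive, $F'$ crosses $\Gamma$ at $a'$ and
$\Delta$ at $c'$ transversally, $s$ is outside $F'$, and \eqref{eq:room} gives
\begin{equation}\label{eq:gap}
\lambda+\lambda'<\angle cuc',\qquad\text{where }
\lambda=\angle cau,\quad\lambda'=\angle ua'c'.
\end{equation}
If $a'\ne a$, then $(a,a',u)$ is positive by \eqref{eq:beta}, as the pocket on
$X$ requires.

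\emph{Step 4: the side on $\Delta$.}
The arc $uc$ of $F$ that avoids $a$ faces $c'$ and has angle $\lambda$. The arc
$uc'$ of $F'$ that avoids $a'$ faces $c$ and has angle $\lambda'$. Measure
$\theta$ from the ray $uc$. By \eqref{eq:gap}, the points $\zeta(\theta)$ with
\[
\lambda<\theta<\angle cuc'-\lambda'
\]
form a nonempty open subarc of $(c,c')$. Use (P3) to place on it, in order and
at rational distance from $u$, those of $z,z'$ that are not $c$ or $c'$.

If $z\ne c$, Lemma~\ref{lem:ray} gives a wedge on $F$ and $\Delta$ with mouth
$uz$ and tip $c$. This includes the case $z=c'$. If $z'\ne c'$, it likewise gives
a wedge on $F'$ and $\Delta$ with mouth $uz'$ and tip $c'$. If $z\ne z'$, then
$(z,u,z')$ is positive, as the pocket on $Y$ requires.

\emph{Step 5: the next rung.}
If $x'=a'$, nothing remains to be placed. Otherwise follow $\Gamma$ backward from
$s$, which is outside $F'$, to the first point $s'$ on $F'$. Then
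$s'\in[a',s)$, so $(s',s,c')$ and $(a',s,c')$ are positive by
Lemma~\ref{lem:wedge}. By (P3), place $x'\sim c'$ on the arc $(s',s)$, so close
to $s$ that $(s',x',c')$ and $(a',x',c')$ are positive. We obtain a wedge on
$\Gamma$ and $F'$ with mouth $x'c'$, tip $a'$ and meeting point $s'$. Its arc on
$F'$ is the arc $c'a'$ avoiding $u$.

All horns and pockets now have their required data. Each boundary path of a
ribbon has been assigned to the arc avoiding the third vertex of the positive
triangle $(a,u,c)$ or $(a',c',u)$. So the ribbons are inscribed in the correct
order. Finally, $x'$ and $c'$ are marked points before $s$ with $x'\sim c'$, and
we can proceed to the next cell.

\subsubsection{A prepared last cell}

Now $x'=c'=t$, and $(a,t,c)$ is a positive rational triangle. By (P1) and
Lemma~\ref{lem:wedge}, place $u\sim a,t,c$ in $U$, inside this triangle and
outside $\Gamma$ and $\Delta$. The arc $uc$ of $F$ that avoids $a$ faces $t$, and
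its angle satisfies
\[
\lambda=\angle cau<\pi-\angle auc<\angle cut.
\]

Suppose first that $u$ is adjacent to $t$. Then $a'=z'=t$ and there is no front
half. If $z\ne c$, use (P3) to place $z\sim u$ at a point $\zeta(\theta)$ with
$\lambda<\theta<\angle cut$, measured from $uc$. Lemma~\ref{lem:ray} gives the
wedge with mouth $uz$ and tip $c$. The triples $(a,t,u)$ and $(z,u,t)$ are
positive, as the two pockets require.

Suppose that $u$ is not adjacent to $t$. Take a ray from $u$ inside the angle
$cut$, at an angle $\theta_0$ from $uc$, where $\theta_0>\lambda$ is slightly
less than $\pi-\angle auc$. The opposite ray is close to $ua$ and lies strictly
inside the angle $aut$. Consider the circle through $u$ and $t$ that is tangent
at $u$ to these rays. One of its arcs from $u$ to $t$ starts strictly inside the
angle $aut$. The other starts strictly inside the angle $cut$, and its angle
$\lambda'=\angle cut-\theta_0$ satisfies $\lambda+\lambda'<\angle cut$. Excluding
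at most two values of $\theta_0$, we may assume that this circle crosses $\Gamma$
and $\Delta$ transversally at $t$.

These conditions are open. By (P1), choose an auxiliary point $g\sim u,t,c$ so
close to a third point of the circle that they hold for
\[
F'=\cir{u,t,g}.
\]
Place $z,z'$ exactly as in Step~4, with $c'=t$. This supplies the wedges and the
pocket on $\Delta$. On $\Gamma$, apply Lemma~\ref{lem:ray} with $(p,q)=(t,a)$ and
the circle $F'$. If $a'=a$, it gives the wedge with mouth $ua'$ and tip $t$.
Otherwise it gives an open subarc of $(a,t)$ of suitable positions for $a'$. Use
(P3) to place $a'\sim u$ there; then $(a,a',u)$ is positive.

The paths $A$ and $B$ of the front ribbon are assigned to the two complementary
arcs $ut$ of $F'$, facing $a$ and $c$ respectively. So this ribbon is also
inscribed in the correct order. This completes the induction and proves
Propositions~\ref{prop:pocket} and~\ref{prop:horn}.\qed

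\section{Completion of the main theorems}\label{sec:completion}

By Lemma~\ref{lem:embedding}, to prove Theorem~\ref{thm:filling} it suffices to
construct a realization while keeping $S$ generic.

\subsection{Tight disks}

\begin{proposition}[The tight case]\label{prop:tight}
Theorem~\ref{thm:filling} holds when $\Omega$ is tight.
\end{proposition}

\begin{proof}
If $\Omega$ has no interior vertex, the given placement is a realization.
Otherwise $\Omega$ is chordless, since a chord would cut it into two triangles,
both of them faces.

\emph{A triangular boundary.}
Let $w$ be the interior third vertex of the face on $p_1p_3$. Deleting $p_3$
leaves a pocket with apex $p_1$, whose base consists of the neighbors of $p_3$
from $w$ to $p_2$. The base is induced because every triangle other than the
outer one is a face. By (P1), place $w\sim p_1,p_2,p_3$ inside the given
triangle. The point $p_1$ is outside $\Gamma=\cir{w,p_2,p_3}$, since otherwise
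$w$ would be strictly inside $\Gamma$. Apply Proposition~\ref{prop:pocket}. The
base lies on the arc $wp_2$ avoiding $p_3$. The face $(p_1,w,p_3)$ is positive,
and the other faces at $p_3$ form a disk inscribed in $\Gamma$.

\emph{A quadrilateral boundary.}
Let $w$ be the interior third vertex of the face on $p_1p_2$. Let $X$ consist of
the neighbors of $p_2$ from $p_3$ to $w$, and let $Y$ consist of the neighbors
of $p_1$ from $p_4$ to $w$. Every triangle of $\Omega$ is a face, so these paths
are induced and share only $w$. Deleting $p_1$ and $p_2$ leaves a horn with mouth
$p_3p_4$ and tip $w$. It is tame by Lemma~\ref{lem:fan}.

By (P2), place $w\sim p_1,p_2,p_3,p_4$ on the open diagonal $p_1p_3$, so close
to $p_3$ that $\angle wp_2p_3<\angle wp_4p_1$. Put $\Gamma=\cir{w,p_2,p_3}$ and
$\Delta=\cir{w,p_4,p_1}$. The angles of the arc $p_3w$ of $\Gamma$ avoiding
$p_2$ and of the arc $p_4w$ of $\Delta$ avoiding $p_1$ have sum
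\[
\angle wp_2p_3+\angle wp_1p_4<\angle wp_4p_1+\angle wp_1p_4=\angle p_3wp_4.
\]
Thus each arc, apart from $w$, lies strictly on the outer side of the tangent at
$w$ to the other circle. The arcs form a wedge with tip and meeting point $w$,
and Proposition~\ref{prop:horn} realizes the horn. The face $(p_1,p_2,w)$ is
positive. The other faces at $p_2$ and at $p_1$ form disks inscribed in $\Gamma$
and $\Delta$.
\end{proof}

\begin{example}[The icosahedron]
The icosahedron is tight, and all its vertices have degree five. The triangular
case above and one pocket step leave a horn with $X=x_0x_1x_2t$ and $Y=y_0y_1t$,
where $t=p_2$. It has four interior vertices $u,v,n,b$. Its links are $u$,
adjacent to $x_0,x_1,y_0$, and $v$, adjacent to $x_2,y_1,t$. Removing the ear
$y_1vt$ prepares the cell containing $u$. Its rear ribbon is the face $x_0uy_0$,
and its front ribbon is the pentagon $x_1nvbu$. The twelve vertices end up on
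three circles, which carry
\[
\{p_3,x_0,x_1,x_2,t\},\qquad\{p_1,y_0,y_1,v,t\},\qquad\{x_1,n,v,b,u\}.
\]
\end{example}

\subsection{Separating cycles}

\begin{proof}[Proof of Theorem~\ref{thm:filling}]
We use induction on the number of faces. By Proposition~\ref{prop:tight}, we may
assume that a cycle $K$ of length three or four, other than the outer cycle,
encloses a vertex. Choose $K$ of length three if possible. Then the disk bounded
by $K$ has no chord.

Delete the interior of $K$. If $K$ has length four, draw a diagonal inside it
that is not already an edge and, when the outer cycle has length four, is not
$p_2p_4$. Such a diagonal exists. Otherwise, after adding $p_2p_4$ in the outer
face when applicable, both diagonals would be drawn outside $K$ without
crossing.

The resulting triangulated disk has fewer faces than $\Omega$, so it has a
realization by induction. In this realization, $K$ bounds one positive rational
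triangle or two that share a diagonal, and all placed points together with $S$
form a generic set. Apply induction again to the chordless disk originally
bounded by $K$, and discard the auxiliary diagonal. Together the two placements
realize $\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The assertion is clear for at most two vertices. A larger simple plane graph
extends, by adding edges and without changing its embedding, to a simple plane
triangulation; see~\cite[Section~1.2]{Kintali}. Place the outer vertices at
$(0,0)$, $(6,0)$ and $(3,4)$. This triangle has sides $6,5,5$ and no right angle,
so its vertex set is generic. Apply Theorem~\ref{thm:filling}, delete the added
edges, and multiply by a common denominator of all coordinates and edge lengths.
\end{proof}

\paragraph{Perspective.}
Each vertex is found by a density argument, often very close to points chosen
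earlier, so the coordinates may be extremely large. It remains open whether
integral drawings exist on grids of polynomial size. The construction also
depends on special position: it does not approximate a prescribed drawing, and it
does not decide whether a vertex can be inserted into a prescribed pentagon.

\end{document}
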